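# Large genus asymptotics for all strata of quadratic differentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjectures of Aggarwal, Delecroix, Goujard, Zograf and Zorich on the large genus asymptotics of Masur–Veech volumes and area Siegel–Veech constants of strata of quadratic differentials. The orders of the zeros are arbitrary, and the error term is quantitative.

## 1. Introduction

Let $\mathcal Q(\mathbf d)$ be the stratum of quadratic differentials that are not squares and have labelled singularities of orders $d_i\ge -1$, where $\sum d_i=4g-4$. Let $n$ be the number of simple poles. Volumes are normalized as in [ADGZZ].

**Theorem 1.** Fix $0<a<1/2$. As $g\to\infty$, uniformly over all $\mathbf d$ with $n\le g^a$,
$$\operatorname{Vol}\mathcal Q(\mathbf d)=\frac4\pi\prod_i\frac{2^{d_i+2}}{d_i+2}\cdot\Big(1+O\Big(\frac{n^2+\log g}{g}\Big)\Big).$$

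**Theorem 2.** In the same range, the non-hyperelliptic component of $\mathcal Q(\mathbf d)$ satisfies
$$c_{\rm area}=\frac14+O\Big(\frac{n^2+\log g}{g}\Big),\qquad 
\sum_{i=1}^g\lambda_i^+=\frac1{24}\sum_i\frac{d_i(d_i+4)}{d_i+2}+\frac{\pi^2}{12}+O\Big(\frac{n^2+\log g}{g}\Big).$$

These theorems prove Conjectures 1 and 2 of [ADGZZ], which assert the same formulas with error $o(1)$ for $n\le\log g$.

**Previous results.** The analogues for Abelian differentials are known; see [A1, CMSZ]. For quadratic differentials, Aggarwal [A2] proved both limits for the principal strata $\mathcal Q(1^{4g-4+n},-1^n)$ with few poles. When all $d_i$ are odd, Duryev–Goujard–Yakovlev [DGY] and Möller–Prado [MP] found exact formulas in terms of "completed volumes", but no asymptotics. The general volume conjecture is listed as open in [MP] and [RZ].

**Method.** Rafi and Zorich [RZ] study fixed genus with many poles. They turn a sum rule for Siegel–Veech constants into a recurrence for normalized volumes. The dominant configurations have coefficients adding up to one, and the others are bounded by induction and give summable errors. We carry this scheme to large genus.

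Their sum rule is the Eskin–Kontsevich–Zorich formula, whose Lyapunov term is not known accurately enough in large genus. We replace it by a new sum rule (Proposition 6), which removes one even zero at each step. A recursion starting from the odd strata was anticipated in [CMS, DGY]. We treat the odd strata with Schur $Q$-functions, whose relevance was pointed out in [EO]. We do not use [A2].

Throughout, fix $a<b<\theta<1/2$ with $\theta>1/3$, and put $\omega_j=j^{1-\theta}$. Constants depend only on these choices unless indicated.

## 2. Cylinder diagrams

A *type* $\sigma$ is a permutation of a set of $2D$ *prongs*. Its cycles are *vertices*, and their lengths $k_v$ are *valences*. A *pole* is a vertex of valence 1. The *corner* $x$ is the sector between the prongs $x$ and $\sigma x$. The stratum $\mathcal Q(\mathbf d)$ corresponds to the valences $d_i+2$, and $D$ is its dimension.

A *diagram* $\Gamma$ consists of a pairing of the prongs into edges, which gives a ribbon graph, and a pairing of the faces of this graph into *cylinders*. Gluing an annulus to each pair of faces gives a closed surface. Its components are the *components* of $\Gamma$.

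For edge lengths $\ell$ and a cylinder $\kappa$, let $\partial_\kappa\ell$ be the difference, and $L_\kappa$ the mean, of the perimeters of its two faces. Put $V_\Gamma=\ker\partial$ and $C_\Gamma=V_\Gamma\cap\{\ell>0\}$. Call $\Gamma$ *admissible* if $C_\Gamma\neq\emptyset$.

Each column of $\partial$ has the form $\pm e_\kappa\pm e_{\kappa'}$. Using a spanning tree, one sees that each component is of one of two kinds.

* *Abelian:* its forms $\partial_\kappa$ satisfy exactly one relation, with coefficients $\pm1$. This says that the horizontal foliation is orientable, so all valences are even. After omitting one form, integer vectors map onto the full integer lattice.
* *Quadratic:* its forms are independent, and integer vectors map onto the lattice of vectors with even sum.

Let $d\nu=\prod_\kappa\delta(\partial_\kappa\ell)\,d\ell$, with one factor omitted for each abelian component. The integer points of $V_\Gamma$ have density $2^{\#\text{quadratic components}}$ with respect to $\nu$. Put
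$$I(\Gamma)=\int_{C_\Gamma}\prod_\kappa w(L_\kappa)\,d\nu,\qquad w(L)=\frac L{e^L-1}.$$
We use three sums of $I(\Gamma)$ over diagrams of type $\sigma$:

* $F(\sigma)$, over connected quadratic diagrams;
* $A(\sigma)$, over connected abelian diagrams;
* $Z(\sigma)$, over diagrams all of whose components are quadratic, with $Z(\emptyset)=1$.

Set
$$B(D)=2^D(D-1)!,\qquad B(0)=1,\qquad f=F/B(D),\qquad z=Z/B(D).$$

A square-tiled surface $X$ with labelled prongs is given by a diagram, an integer point of $C_\Gamma$, and a height and a twist for each cylinder. Give $X$ the weight $e^{-h|X|}$, where $|X|$ is the number of squares. Each cylinder then contributes $L/(e^{hL}-1)$. So the connected quadratic surfaces have total weight $\sim2F(\sigma)h^{-D}$ as $h\to0$. The standard normalization is $\operatorname{Vol}=2D\lim N^{-D}\#\{|X|\le 2N\}$, with only the vertices labelled [DGZZ, DGY]. Hence
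$$\operatorname{Vol}\mathcal Q(\mathbf d)=4f(\sigma)\prod_v 2^{k_v}/k_v. \tag{1}$$
Our goal is therefore $f\to1/\pi$. Adding a bivalent vertex (a marked point) multiplies $F$ and $Z$ by $2D$, so it preserves $f$ and $z$ when $\sigma\ne\emptyset$.

In the same way $A(\sigma)=\frac14(d-1)!\operatorname{Vol}\mathcal H\prod k_v$, where $\mathcal H$ is the corresponding Abelian stratum and $d=D+1\ge2$ is its dimension. By [A1], $\operatorname{Vol}\mathcal H\prod (k_v/2)$ is bounded over all strata. Thus
$$A(\sigma)\le C\,2^{\#\text{vertices}}(d-1)!. \tag{2}$$

**Contraction.** For a set $T$ of edges, form $\Gamma/T$ by deleting the sides of $T$ from the faces and discarding the cylinders whose faces become empty. These cylinders are called *thin*. We use this only when the emptied faces are paired with each other.

The prongs of $T$ cut each vertex they touch into *arcs*, which are possibly empty runs of other prongs. The boundary *circles* of the ribbon subgraph $T$ alternate between edge sides and arcs. A circle whose arcs contain a prong becomes a *new* vertex of $\Gamma/T$. Every other circle is a face of a thin cylinder.

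Cutting the surface along $T$ gives *pieces*: the thin cylinders and the components of $\Gamma/T$. The *dual graph* has edge set $T$, and its nodes are the pieces adjacent to $T$. The degree of a piece is its number of arcs.

Finally, let $N=D_0+q+d_1+\dots+d_c$, $p_0=D_0/N$ and $p_i=d_i/N$. Stirling's formula gives
$$\frac{B(D_0)\prod_i(d_i-1)!}{B(N)}\le C^{c+q+1}N^{-q}\,p_0^{D_0}\prod_{i=1}^c d_i\,(p_i/2)^{d_i}. \tag{3}$$

## 3. Odd types

**Proposition 3.** Let $\sigma\neq\emptyset$ have only odd valences and $n$ poles. Put $t=(n-D^b)_+$.

(a) $z(\sigma)\le C\sum_{1\le j\le\sqrt{2D}}e^{-j^2}\omega_j^{\,t}$.

(b) If $D$ is even and $n\le D^b$, then $f(\sigma)$ and $z(\sigma)$ both equal $1/\pi+O((1+n)^2/D)$.

*Proof.* We may assume that $D$ is large. For any ribbon graph of type $\sigma$, the face perimeters are linearly independent. Indeed, the coefficients of a relation would alternate in sign around an odd vertex. In particular all components are quadratic.

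Let $\delta_\epsilon$ be the uniform density on $[-\epsilon,\epsilon]$. Following the idea of [DGY], define the completed count
$$\bar Z(\sigma)=\sum_\Gamma\lim_{\epsilon\to0}\int_{\ell>0}\prod_\kappa\delta_\epsilon(\partial_\kappa\ell)\,w(L_\kappa)\,d\ell .$$
Let $\bar F$ be its connected part, and put $\bar z=\bar Z/B(D)$. By dominated convergence each limit exists. It lies between $I(\Gamma)$ and the same integral over $V_\Gamma\cap\{\ell\ge0\}$. So $f\le z\le\bar z$.

**Step 1: an exact formula.** Let $Q_\mu=2^{\operatorname{length}\mu}P_\mu$ be the Schur $Q$-functions, indexed by strict partitions [M, III.8]. In particular $\sum Q_my^m=\exp(2\sum_{i\text{ odd}}p_iy^i/i)$, where in Steps 1 and 2 the $p_i$ are power sums.

Consider Hermitian matrices $Y$ with Gaussian weight $e^{-\operatorname{tr}\Lambda Y^2}$, where $\Lambda=\operatorname{diag}(\lambda_i)$. Proposition (K′) of [DIZ], after rescaling $\Lambda$, says that $\langle P_\nu(Y)\rangle=0$ if $\nu$ has an odd part, and that
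$$\langle P_{2\mu}(Y)\rangle=\prod_i(\tfrac12)_{\mu_i}\,P_\mu(\Lambda^{-1}).$$
Here $(\frac12)_m$ is the rising factorial. Write $p_\sigma=\prod_vp_{k_v}=\sum_\nu X^\nu P_\nu$. Then $\langle p_\sigma(Y)\rangle$ is an explicit polynomial in the odd power sums of $\Lambda^{-1}$.

By Wick's theorem, $\langle p_\sigma(Y)\rangle$ is also the sum of $\prod_{\rm edges}(\lambda_i+\lambda_{i'})^{-1}$ over ribbon graphs of type $\sigma$ with coloured faces. This product is the Laplace transform of the density of the perimeters under $d\ell$. Give $\lambda_i$ multiplicity $N_i$ and compare coefficients of $N_1\cdots N_m$. It follows that the total perimeter density of graphs with $m$ labelled faces is a polynomial. It is obtained from the monomials with $m$ factors by replacing $p_i$ with $L^{i-1}/(i-1)!$ and summing over assignments of the factors to the faces.

Pairing the faces therefore gives
$$\bar Z(\sigma)=\sum_{|\mu|=D}X^{2\mu}\prod_i(\tfrac12)_{\mu_i}\;\mathbf E P_\mu. \tag{4}$$
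Here $\mathbf E$ is the formal centred Gaussian expectation with
$$\mathbf E\,p_ip_{i'}=\int_0^\infty\frac{L^{i+i'-2}\,w(L)\,dL}{(i-1)!\,(i'-1)!}=\frac{(i+i'-1)!\,\zeta(i+i')}{(i-1)!\,(i'-1)!}.$$
Put $\phi(y)=\log(\pi y/\sin\pi y)=\sum_{m\ge1}\zeta(2m)y^{2m}/m$. Then
$$\sum_{\mathbf m}\mathbf E[Q_{m_1}\cdots Q_{m_j}]\,y^{\mathbf m}=\prod_i H(y_i)\prod_{i<i'}e^{\phi(y_i+y_{i'})-\phi(y_i-y_{i'})},\qquad H(y)=\sqrt{\frac{2\pi y}{\sin2\pi y}}. \tag{5}$$
All factors have nonnegative coefficients.

The function $H(y)\sqrt{1-4y^2}$ is analytic for $|y|<1$ and equals $\sqrt2$ at $y=\pm1/2$. So $[y^m]H=2^{m+1}(\pi m)^{-1/2}(1+O(1/m))$ for even $m$, and the odd coefficients vanish. Since $X^{(2D)}=1$, for even $D$ the term $\mu=(D)$ contributes $1/\pi+O(1/D)$ to $\bar z$.

**Step 2: the other terms.** Let $\mu$ have $j\le\sqrt{2D}$ parts. Put $s=D-\mu_1$ and $M=D!/\prod\mu_i!$. Then $M\ge\binom Ds$ and $M\ge\prod_i i^{\mu_i}\ge2^s$. Since $\mu$ is strict, $(\log M)/j^2\to\infty$ as $j\to\infty$.

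Call a quantity *harmless* if it is at most $C_\epsilon^{j^2}e^{\epsilon s}$ for every $\epsilon>0$. By the above, a harmless quantity is $O_\epsilon(M^\epsilon)$ for every $\epsilon>0$.

Schur's formula is $Q_\mu=\operatorname{Pf}(Q_{(\mu_i,\mu_{i'})})$, where $Q_{(m,m')}=Q_mQ_{m'}+2\sum_{i=1}^{m'}(-1)^iQ_{m+i}Q_{m'-i}$. It writes $Q_\mu$ as a signed sum of at most $j^j\prod_{i\ge2}(2\mu_i+1)$ products $Q_{m_1}\cdots Q_{m_j}$, and this number is harmless. Each $\mathbf m$ arises from $\mu$ by moving boxes to earlier rows. The same holds for $Q_{2\mu}$.

In (5), put $y_i=e^{-\epsilon}/2$ for $i\ge2$. The cofactor of $H(y_1)$ is then analytic and bounded by $C_\epsilon^{j^2}$ on a fixed disc of radius greater than $1/2$. Hence $|\mathbf EP_\mu|\le 2^D\mu_1^{-1/2}$ up to a harmless factor. Also $\prod(\frac12)_{\mu_i}\le\mu_1^{-1/2}D!/M$ and $D/\mu_1\le j$. So $\mu$ contributes at most $|X^{2\mu}|/M$ to $\bar z$, up to a harmless factor.

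For the scalar product in which $P_\nu$ and $Q_\nu$ are dual, we have $X^{2\mu}=(p_\sigma,Q_{2\mu})$ and $(p_\sigma,\prod Q_{m_i})=[x^{\mathbf m}]p_\sigma$. Take $x_i=(\mu_i/D)^\theta$. This sequence decreases, so
$$[x^{\mathbf m}]p_\sigma\le p_\sigma(x)/x^{2\mu}.$$
By Stirling's formula, $x^{-2\mu}\le M^{2\theta}$ up to a harmless factor. Moreover $p_k(x)\le1$ for $k\ge3$, and $p_1(x)\le\min(\omega_j,\,1+sD^{-\theta})$. Thus $p_\sigma(x)\le\omega_j^t\exp(sD^{b-\theta})$, and the exponential is harmless.

Altogether, $\mu$ contributes at most $Ce^{-j^2}\omega_j^tM^{\theta-1/2}$. There are $e^{O(\sqrt s)}$ partitions with a given $s$, and $M\ge\max(2,D/s)^s$. This proves (a), even for $\bar z$. It also shows that for $t=0$ the terms with $s>s_0$ total $O(1/D)$, if $s_0$ is a large constant.

For fixed $s\ge1$ and $n\le D^b$, we claim that
$$\#\{\text{sets of vertices of total valence}\le2s\}=O_s\big((1+n)^2D^{s-1}\big). \tag{6}$$
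Indeed, a set with $i$ poles and $l$ other vertices has $i+3l\le2s$, so $s-l\ge\max(1,i/2)$. For $1\le s\le s_0$, the count (6) bounds $|X^{2\mu}|$ up to a constant, while $M\ge(D/s)^s$. So in case (b), $\bar z=1/\pi+O((1+n)^2/D)$.

**Step 3: disconnected diagrams.** From now on $n\le D^b$. We have $\bar Z-\bar F\le\sum_U\bar Z(U)\bar Z(U^c)$, where $U$ runs over nonempty sets of vertices of total valence $2d\le D$.

By (a), $\bar z(U^c)\le Ce^{o(d)}$ and $\bar z(U)\le Cy^{n(U)}$, where $y=(2d)^{1/3}$. With $x_1=(1-d/D)^\theta$ and $x_2=(d/D)^\theta$, for given $d$ we have
$$\sum_U y^{n(U)}\le(1+yx_2)^n\,x_1^{-2(D-d)}x_2^{-2d}\le Cd\,e^{o(d)}\binom Dd^{2\theta}.$$
Also $B(d)B(D-d)/B(D)\le2/\binom Dd$. We sum as in Step 2, using (6) for bounded $d$. This gives $\bar Z-\bar F=O((1+n)^2/D)B(D)$.

**Step 4: inadmissible diagrams.** Suppose a connected $\Gamma$ contributes to $\bar F-F$. Then $V_\Gamma\cap\{\ell\ge0\}$ spans $V_\Gamma$, and the set $T$ of edges whose length vanishes on $V_\Gamma$ is nonempty. There are no thin cylinders, because the perimeters are independent.

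Since $V_{\Gamma/T}=V_\Gamma$, a dimension count shows that $|T|$ equals the number $c$ of abelian pieces. Their relations give $c$ independent integer forms in the lengths of $T$. The determinant of these forms is at least 1 in absolute value, so $\Gamma$ contributes at most $I(\Gamma/T)$. The dual graph is connected with $c$ edges. So it is either a tree with one quadratic piece, or has one cycle and no quadratic piece.

Remove abelian leaves one at a time. A leaf of dimension $d$ is cut off by a loop. It has just one vertex, of valence $2d-2$, because untouched vertices are odd. There are at most $2D$ choices for the loop, and $A\le C(d-1)!$ by (2). The remaining type is odd and has at most one more pole.

In the tree case, apply (a) to the final type and use (3). Relative to $B(D)$, the contribution is at most
$$C\sum_{j\le\sqrt{2D}}e^{-j^2}\sum_{c\ge1}\Big(C\omega_jD\sum_{d=2}^D d\,e^{d/10}(d/2D)^d\Big)^c=O(1/D).$$

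In the other case we are left with a cycle of abelian pieces, each with two arcs and at most two vertices. There are $O(D^2)$ choices for one edge. Each further edge is determined by at most two arc lengths and one position, which gives $O(Dd^2)$ choices. The dimensions now add up to $D$, so (3) bounds the total by $O(D^22^{-D/2})B(D)$. This proves (b). ∎

As a check, (4) gives $\bar Z(5,1,1,1)=21\pi^4/64-\pi^4/64$. By (1) this is the completed volume $2\pi^4/3$ of $\mathcal Q(3,-1^3)$ computed in [DGY].

## 4. Degenerations

This section is a quantitative substitute for the classification of configurations in [MZ].

Let $\tau$ be a type with $2N+2$ prongs, $n$ poles and at most two bivalent vertices. Let $\Gamma$ be an admissible diagram of type $\tau$ with only quadratic components. Take a facet of $\overline{C_\Gamma}$, and let $T$ be the set of edges vanishing on it. These edges lie in one component, and their lengths are positively proportional on $V_\Gamma$. The interior of the facet is $C_{\Gamma/T}$.

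Suppose there are $q$ thin cylinders and $c$ abelian pieces, the latter of types $\sigma_i$ and dimensions $d_i$. The quadratic components of $\Gamma/T$ form the *core*. Let its type $\sigma_0$ have $2D_0$ prongs, and put $u=N+1-D_0$. Counting dimensions gives
$$|T|=1+c+q,\qquad u=1+q+\textstyle\sum d_i.$$

Every piece outside the core has degree at least 2. For an abelian piece this holds because its relation would otherwise force an edge length to vanish on $V_\Gamma$. If $\eta$ is the number of arcs in the core, summing degrees gives
$$\eta+\sum_{\text{non-core pieces}}(\deg-2)=2. \tag{7}$$
The dual graph has at most two loops. If a vertex has only one prong of $T$, the corresponding edge is a loop of the dual graph.

The *degeneration* of the facet is the following data: the set $T$, the thin cylinders, and the division of the other prongs among the abelian pieces and the core.

For $e\in T$, let $J_e$ be the integral of $\prod w(L_\kappa)\,\delta(\ell_e)\,d\nu$ over the facet. The form $\ell_e$, the constraints of the thin cylinders and the relations of the abelian pieces are $|T|$ independent integer forms in the lengths of $T$. So $J_e\le I(\Gamma/T)$. Summing over the facets with a given degeneration,
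$$\sum J_e\le Z(\sigma_0)\prod_iA(\sigma_i). \tag{8}$$
Define the *mass* of the degeneration to be $e^{u/10}B(D_0)\prod_iA(\sigma_i)/B(N)$.

Now discard the untouched vertices of the core, and cut out the core arcs (even empty ones) from the other vertices. What remains is a collection of whole vertices and intervals, which we call *blocks*. They contain $2u$ prongs in all.

**Lemma 4.** (a) For some constant $u_0$, the degenerations with $u>u_0$ have total mass $O(N^{-2})$.

(b) Every degeneration is of one of the following kinds.

* *Simple:* $|T|=1$.
* *Chain:* $c=0$, and $T$ consists of $u\ge2$ loops that join adjacent prongs and bound a chain of thin cylinders. There are at most $u$ blocks.
* *Pocket:* $c=0$, and an edge of $T$ joining two poles bounds a thin cylinder. Each edge of $T$ that does not join two poles is twice as long and joins adjacent prongs. If $\eta>0$, there are $u+1$ blocks, two of which are poles.
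* *Torus:* $\eta=0$, and there are $u$ blocks, one of which is a pole.
* *Minor:* there are at most $u-1$ blocks.

*Proof.* (a) Two thin cylinders of degree 2 can be adjacent only across a loop at a bivalent vertex. So (7) gives $q\le c+C$. By (7) there are also at most $C^{c+1}$ choices for the abstract ribbon graph $T$, together with the grouping of its circles into pieces of each kind. Fix this choice and the $d_i$.

The arc lengths of the $i$th abelian piece can be chosen in at most $(2d_i)^4$ ways. With at most four exceptions, a block meeting $T$ contains at least two of its prongs. So there are at most $|T|+2$ such blocks. Their positions can be chosen in at most $(2N+2)^{c+q+3}$ ways, and this determines $T$.

Untouched odd vertices go to the core. The bivalent vertices give at most $(c+1)^2$ choices. Of the other untouched vertices, at most $(d_i-2)/2$ go to piece $i$, and at most $D_0/2$ go to the core. Since $p_0+\sum p_i\le1$ in the notation of (3), the number of such assignments is at most $p_0^{-D_0/2}\prod p_i^{-(d_i-2)/2}$. Moreover (2) gives $A(\sigma_i)\le C2^{d_i/2}(d_i-1)!$.

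By (3), the total mass for given $d_1,\dots,d_c$ is at most
$$C^{c+1}N^3\prod_i d_i^6\,(2d_i/3N)^{d_i/2}.$$
For fixed $m$ we have $\sum_{d=m}^Nd^6(2d/3N)^{d/2}=O(N^{-m/2})$. So the terms with $c\ge5$ or with some $d_i\ge10$ total $O(N^{-2})$. In the remaining terms $u$ is bounded.

(b) Assume $|T|\ge2$. Let $Y$ be the union of the non-core pieces and a small neighbourhood of $T$. It is connected by (7). Let $\gamma$ be its genus, $\beta$ its number of boundary circles, and $\beta'$ the number of vertices carrying a core arc. The Euler characteristic of $Y$ is its number of vertices minus $u$. Hence
$$\#\text{blocks}=u+2-2\gamma+\eta-\beta-\beta'.$$
Each abelian piece has positive genus, so $\gamma\ge c$.

*Case $\eta=2$.* If $c=0$, we have a chain. If $c\ge1$ and $\beta+\beta'\ge3$, the degeneration is minor. Suppose $c\ge1$ and $\beta=\beta'=1$. Then the dual graph is a cycle, and an edge adjacent to the core is a closed curve. Its complement in $Y$ is connected and contains an abelian piece. So $\gamma\ge2$, and the degeneration is minor.

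*Case $\eta=1$.* There are $u+1-2\gamma$ blocks, so we may assume $\gamma=c=0$. The dual graph has one cycle, which passes through a cylinder of degree 3. Since $\gamma=0$, this cycle cannot cross a cylinder from one face to the other. So it is a single edge whose two sides form a face. This edge joins two poles, and we have a pocket.

*Case $\eta=0$.* Now $Y$ is a whole quadratic component, so $\sum_{v\in Y}(k_v-2)=4\gamma-4$.

* If $\gamma\ge2$, the degeneration is minor.
* If $\gamma=1$, there is a pole, since otherwise $Y$ would be a flat torus and hence abelian.
* If $\gamma=0$, there are at least four poles. Each is an end of an edge that is a dual loop. So both dual loops join two poles, and by (7) we have a chain of cylinders with a pocket at each end. ∎

**Counting rule.** A degeneration with $u\le u_0$ has mass $O(N^{1-u})$. It is determined, up to $O(1)$ choices, by one prong from each block. So we count a factor $O(N)$ for a general block, $n$ for a block that is a pole, and $O(1)$ for a block containing a prescribed prong.

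## 5. The sum rule

Let $x,y$ be distinct corners of $\tau$. Define $S(\tau)=S(\tau;x,y)$ like $Z(\tau)$, with two changes. We keep only the diagrams in which $x$ and $y$ lie on opposite faces of one *marked* cylinder. We give that cylinder the weight $e^{-L}$ in place of $w(L)$; note that $e^{-L}\le w(L)$. Let $S^\circ$ be the connected part of $S$.

Let $e$ be the edge joining the *prongs* $x$ and $y$, and let $\tau/e$ be the contracted type. Put $Z(\tau/e)=0$ if the contraction empties a face. Let $z^\sharp$ be the maximum of $e^{-u/10}z(\sigma_0)$ over the non-simple degenerations with $e\in T$.

**Lemma 5.**

(i) If $x,y$ lie on distinct vertices and neither is a pole, then $S=Z(\tau/e)+O((1+n)N^{-2})B(N)z^\sharp$.

(ii) If $x,y$ are non-adjacent on one vertex of valence $k$, then $S=Z'(\tau/e)+O((1+n/k)N^{-1})B(N)z^\sharp$. Here $Z'\le Z$ counts the diagrams in which both new vertices lie in the same component.

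(iii) Unless $x,y$ both lie on poles, $S\le Z(\tau/e)+CB(N)z^\sharp$.

Parts (i) and (ii) also hold for $S^\circ$, with main term $F(\tau/e)$.

*Proof.* Weight square-tiled surfaces by $2^{-\#\text{components}}e^{-h|X|}$. The corners $x,y$ are joined by a vertical unit segment exactly when there is a marked cylinder, of height 1 and with one particular twist. Such surfaces have total weight $(S+o(1))h^{-N}$.

Rotate these surfaces by a right angle. We obtain exactly the surfaces in which $e$ is a horizontal edge of length 1. Count them diagram by diagram. After scaling by $h$, the slice $\{\ell_e=1\}$ of $C_\Gamma$ converges to the face $\{\ell_e=0\}$. The coefficient of $h^{-N}$ is $J_e$ if this face is a facet and $\ell_e$ takes the value 1 on the integer points of $V_\Gamma$. Otherwise it is zero.

Simple facets correspond bijectively to admissible diagrams of type $\tau/e$ with only quadratic components, and for them $J_e=I(\Gamma/e)$. Indeed, the constraints of such a diagram are surjective, so $e$ can be inserted with a small positive length. By the even-sum description in §2, the value $\ell_e=1$ is attained exactly when both sides of $e$ lie in one component of $\Gamma/e$. This gives the main terms.

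For the other facets we use (8), Lemma 4 and the counting rule. Chains and pockets cannot occur in (i) or (ii).

In (i), two blocks are prescribed. Minor degenerations have mass $O(N^{-2})$, and tori have mass $O(nN^{-2})$.

In (ii), one block is prescribed. These two masses become $O(1/N)$ and $O(n/N)$. A torus with $u\le u_0$ requires $k\le2u_0$.

In (iii), pockets do not contribute, because $\ell_e$ would be even. All other kinds have mass $O(1)$. ∎

Now let $\sigma$ have no bivalent vertices, $n$ poles and $r$ even vertices. Write $\sigma'\prec\sigma$ if $\sigma'$ has no bivalent vertices and its parameters satisfy $D'<D$, $n'\le n+3$ and $r'\le r+3$. Put
$$z^*(\sigma)=\max_{\sigma'\prec\sigma}e^{-(D-D')/20}z(\sigma').$$

Suppose $r\ge1$, and let $P$ be an even vertex of smallest valence $k\ge4$. We use two operations on $\sigma$:

* $\sigma^v$ merges $P$ with a vertex $v\ne P$ into one vertex of valence $k+k_v-2$;
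* $\sigma_{[m]}$, for odd $1\le m\le k-3$, replaces $P$ by two vertices of valences $m$ and $k-2-m$.

Define
$$(\mathcal P\varphi)(\sigma)=\frac1{2D-2}\Big(\sum_{v\ne P}k_v\,\varphi(\sigma^v)+2\sum_{m}\varphi(\sigma_{[m]})\Big).$$
Since $(2D-k)+(k-2)=2D-2$, this is a Markov operator. Each step lowers both $D$ and $r$ by one.

**Proposition 6.** With $\mathcal E(\sigma)=C(k+n)D^{-2}z^*(\sigma)$,
$$z(\sigma)\le\mathcal Pz(\sigma)+\mathcal E(\sigma),\qquad f(\sigma)\ge\mathcal Pf(\sigma)-\mathcal E(\sigma).$$

*Proof.* Form $\tau$ by replacing $P$ with a vertex $P_1$ with prongs $1,\dots,k-1$ and a vertex $P_2$ with prongs $1,2,3$. At each of them, mark the corner between the last and the first prong. Here $N=D$, and by Lemma 5(i) the main term of $S(\tau)$ is $Z(\sigma)$.

Give prong $i$ of $P_1$ or $P_2$ the sign $(-1)^{i-1}$, and give all other prongs the sign 0. Let $\rho_e$ be the sum of the signs at the two ends of an edge $e$. The signs cancel at every corner except the two marked ones. So $\rho\in V_\Gamma$. Along $\rho$, the marked circumference grows at rate 2 and all other circumferences are constant. The divergence theorem on each cone gives
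$$2S(\tau)=\sum_{\rm facets}\rho_eJ_e. \tag{9}$$
Here $e$ is any edge of $T$, and $J_e$ now includes the marked weight. We have $|\rho_e|\le2$.

**Main terms.** There are three families of simple facets with $\rho_e\neq0$. We first sum each family exactly, and only then apply Lemma 5 to the contracted marked types.

1. The edge joins prong $i$ of $P_1$ to one of the $k_v$ prongs of an unmarked vertex $v$. The contracted marked type does not depend on $i$, and $\sum_i(-1)^{i-1}=1$. The same holds for $P_2$. By Lemma 5(i), the main term is $2\sum_vk_vZ(\sigma^v)$.

2. The edge joins prongs $i$ and $i+m+1$ of $P_1$, where $m\le k-5$ is odd. The contracted marked type depends only on $m$, and $\sum_{i=1}^{k-m-2}2(-1)^{i-1}=2$. By Lemma 5(i), the main term is $2Z(\sigma_{[m]})$.

3. The edge joins prong $i$ of $P_1$ to a prong $i'$ of $P_2$ with $i'\equiv i\pmod2$. After contraction, the marked corners are $i-i'+2$ prongs apart on a vertex of valence $k$. They cannot coincide, since they lie on different faces. For each distance $m+1\in\{2,4,\dots,k-2\}$, the rates add up to $2-2+2=2$. By Lemma 5(ii), the main term is $2Z'(\sigma_{[m]})$.

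There is also the chain in which the marked cylinder is thin and is bounded by the two loops around the marked corners. It contributes exactly $2Z(\sigma_{[k-3]})$. This supplies the value of $m$ missing from family 2.

**Other facets.** The circumference of a thin cylinder is proportional to $\ell_e$. So if $\rho_e\ne0$, only the marked cylinder can be thin. This excludes all other chains. It also excludes pockets, since the marked corners are not at poles.

Suppose first that the marked cylinder is outside the core. Then (8) applies, and two blocks are prescribed, one at each marked corner. The total mass is $O((1+n)D^{-2})$.

Suppose next that the marked cylinder is in the core. Then $T$ contains one of the $k+2$ prongs of $P_1,P_2$, and $\eta>0$. The degeneration is minor, and the total mass is $O(k/D)$. In (8) we may now replace $Z(\sigma_0)$ by $S(\sigma_0)$.

The marked corners of $\sigma_0$ are not both at poles. Otherwise the core would have two circles, each made of one loop and one arc with a single prong. As $P_2$ is trivalent, the other side of its loop would bound an unmarked thin cylinder, which is impossible.

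So Lemma 5(iii) applies to $\sigma_0$. It gains the factor $B(D_0-1)/B(D_0)\le Cu/D$.

**Collecting the errors.** Every core appearing in these errors has fewer than $2D$ prongs. It consists of vertices of $\sigma$ and at most three others. Indeed, each contraction creates at most two core vertices. When two contractions occur in succession, a vertex created by the first is marked and is destroyed by the second.

So after deleting bivalent vertices, all these cores are $\prec\sigma$. In particular, in the last case above,
$$S(\sigma_0)\le CD^{-1}e^{u/10}B(D_0)\,z^*(\sigma).$$
Lemma 5(i) was used once with $N=D$, and $O(D)$ times with $N=D-1$. Lemma 5(ii) was used $O(k)$ times with $N=D-1$. Therefore
$$Z(\sigma)=\sum_vk_vZ(\sigma^v)+\sum_m(Z+Z')(\sigma_{[m]})+O\big((k+n)D^{-2}\big)B(D)z^*(\sigma).$$
Since $Z'\le Z$ and $B(D)=(2D-2)B(D-1)$, the first inequality follows.

For the second inequality, restrict (9) to connected diagrams. The cancellations and error bounds are unchanged. In family 2 and in the chain, the contraction may disconnect the surface. After the cancellation these terms are nonnegative, and we discard them. ∎

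As a check, take $\sigma=(4,1^6)$ and keep the discarded terms. The identity becomes $F(4,1^6)=6F(3,1^5)+20F(1^4)^2$. The genus zero volumes of [AEZ] give $2\pi^4=\frac{27}{16}\pi^4+\frac5{16}\pi^4$.

## 6. Proof of Theorem 1

The recurrence can create poles, so we first need a bound that holds for all $n$.

For a type without bivalent vertices, put $E=D-r\ge D/2$ and $t=(n-E^b)_+$. The operator $\mathcal P$ preserves $E$. For a large constant $K$, set
$$W_j(\sigma)=e^{-j^2}\omega_j^{\,t}\exp(K\omega_j^3\,r/D),\qquad W(\sigma)=\sum_{1\le j\le1+\sqrt{2D}}W_j(\sigma).$$
For the empty type we take $r/D=0$. Since $\theta>1/3$, we have $\omega_j^3=o(D)$ in this range of $j$.

**Claim: $z\le C_1W$ for some constant $C_1$.**

A step of $\mathcal P$ lowers $r/D$ by at least $1/(2D)$. It creates poles with probability at most $4/D$, and it creates at most two. So for large $D$,
$$\mathcal PW_j\le e^{-K\omega_j^3/2D}\big(1+4\omega_j^2/D\big)W_j\le\big(1-(K/4-4)\,\omega_j^3/D\big)W_j. \tag{10}$$

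Let $\sigma'\prec\sigma$ and $u=D-D'$. Then $r'/D'\le r/D+7u/D$ and $t'\le t+3+4uE^{b-1}$. So for $D$ large in terms of $K$,
$$e^{-u/20}W(\sigma')\le\sum_{j\le1+\sqrt{2D}}\omega_j^3W_j(\sigma). \tag{11}$$

We prove the claim by induction on $D$. Choose $C_1$ to cover bounded $D$ and, by Proposition 3(a), all types with $r=0$. In the remaining cases $k+n\le2D$, so (11) and the induction hypothesis give
$$\mathcal E(\sigma)\le2CC_1D^{-1}\sum_j\omega_j^3W_j(\sigma).$$
If $K/4-4\ge2C$, then Proposition 6 and (10) give $z(\sigma)\le C_1W(\sigma)$. This proves the claim.

Now let $\sigma$ be the type of a stratum as in Theorem 1, with marked points deleted. Then $E=2g-2+\#\{\text{odd vertices}\}$ is even. For large $g$ we have $E\ge g$ and $n\le E^b/2$.

Run the Markov chain $\sigma=\sigma^{(0)},\dots,\sigma^{(r)}$. It ends at an odd type with $2E$ prongs. Let $\xi$ be the number of poles created. Since $r\le E$, for every $y\ge1$,
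$$\mathbb E\,y^\xi\le(1+4y^2/E)^r\le e^{4y^2}.$$

Along the chain $t\le\xi$. By the claim and (11), both $z(\sigma^{(i)})$ and $z^*(\sigma^{(i)})$ are at most
$$\Psi=C_1\sum_{j\ge1}e^{-j^2+K\omega_j^3}\,\omega_j^{\xi+3}.$$
Since $\omega_j^3=o(j^2)$, the moment bound gives $\mathbb E[2^\xi\Psi]=O(1)$.

At step $i$ the smallest even valence is at most $4E/(r-i)$. Hence
$$\sum_{i<r}\mathbb E\,\mathcal E(\sigma^{(i)})\le \frac C{E^2}\sum_{i<r}\mathbb E\Big[\Big(\frac E{r-i}+n+\xi\Big)\Psi\Big]=O\Big(\frac{n+\log E}E\Big).$$

If $n+\xi\le E^b$, then Proposition 3(b) applies to $\sigma^{(r)}$. Otherwise $\xi\ge E^b/2$, so $2^\xi\ge E$. In both cases $f(\sigma^{(r)})$ and $z(\sigma^{(r)})$ equal $1/\pi+O((1+n)^22^\xi\Psi/E)$.

Iterating Proposition 6 now gives
$$\frac1\pi-C\varepsilon\le f(\sigma)\le z(\sigma)\le\frac1\pi+C\varepsilon,\qquad\varepsilon=\frac{n^2+\log g}g. \tag{12}$$
Theorem 1 follows from (1). ∎

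## 7. Proof of Theorem 2

Marked points do not affect $c_{\rm area}$, so we delete them. We use the following formula from [DGZZ], which is based on [EKZ]. On each component of a stratum, $\frac{\pi^2}3c_{\rm area}$ is the limiting average, over square-tiled surfaces, of the sum of height/circumference over the horizontal cylinders. Let $\bar c$ be the volume-weighted mean of $c_{\rm area}$ over the components.

Inserting height/circumference changes the weight of one cylinder to $1/(4\sinh^2(hL/2))\sim(hL)^{-2}$. For fixed $L$, the sum over the remaining parameters is $O(h^{2-D})$, uniformly in $L$. So we may let $h\to0$ term by term in $L$, as in Lemma 5. Only facets on which this cylinder is thin contribute.

Suppose $L$ takes the values $m\mathbb Z$ on the integer points of $V_\Gamma$. Then the cylinder contributes $2\zeta(2)m^{-1}h^{-D}$ times the integral of $\prod w\cdot\delta(L)\,d\nu$ over the facet. This integral is at most $J_e$, for any edge $e$ on the boundary of the cylinder. For a chain with connected core, $m=1$ and the integral equals $I(\Gamma/T)$.

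We divide by $2F(\sigma)h^{-D}$ and use (8) with $\tau=\sigma$ and $N=D-1$:
$$2\bar c\,F(\sigma)=\sum_{\rm chains}F(\sigma_0)+O\Big(\sum_{\rm chains}(Z-F)(\sigma_0)+\sum_{\rm others}q\,Z(\sigma_0)\prod_iA(\sigma_i)\Big).$$

The diagrams are connected, so $\eta=0$ forces $u=D$. By Lemma 4 and the counting rule, the degenerations with $q\ge1$ that are not chains have total mass $O(1+n^2)$. By §6, $z^*(\sigma)=O(1)$. So the last sum is $O(\varepsilon)B(D)$.

Since there are no bivalent vertices, a chain has a single cylinder. It is specified by an unordered pair of corners whose four prongs are distinct and do not form a whole vertex. There are $2D^2(1+O(\varepsilon))$ such pairs.

Each resulting type $\sigma_0$ has genus $g-1$ and at most $n+2$ poles. We apply (12) with a slightly larger $a$. It shows that $F(\sigma_0)$ and $Z(\sigma_0)$ both equal $\pi^{-1}B(D-2)(1+O(\varepsilon))$. Therefore
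$$\bar c=D^2\,\frac{B(D-2)}{B(D)}\,(1+O(\varepsilon))=\frac14+O(\varepsilon).$$

For $g\ge5$ the stratum has exactly one non-hyperelliptic component [L]. A hyperelliptic component has volume at most $C^D/D!$, by the explicit formulas of [G, Proposition 1]. On every component, the formula of [EKZ] states that
$$\sum_{i=1}^g\lambda_i^+=\frac1{24}\sum_i\frac{d_i(d_i+4)}{d_i+2}+\frac{\pi^2}3c_{\rm area}.$$
Since $\lambda_i^+\le1$, this gives $c_{\rm area}=O(g)$ on every component. So the hyperelliptic component has a negligible effect on $\bar c$. This proves the first assertion of Theorem 2, and the same formula gives the second. ∎
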